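\documentclass{article}
\usepackage{amsmath,amssymb,a4wide}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\demo}{\noindent\textit{Proof}: }
\newcommand{\fin}{\hfill$\Box$\medskip}
\newcounter{nrem}
\newcommand{\rem}{\medskip\stepcounter{nrem}\noindent\textbf{Remark \thenrem.\ }}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\begin{document}

\title{Multiplicity estimates and the number of solutions in Roth's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\hrulefill

\bigskip

\noindent\textbf{Abstract:} We prove that a real algebraic irrational number has only $O(\delta^{-2})$ rational approximations of exponent $2+\delta$, and that $O(\delta^{-2})$ subspaces suffice in the parametric Subspace Theorem. The previous bounds were $\delta^{-3}$, up to logarithms. It follows that the denominators of the convergents of an algebraic number satisfy $\log\log q_n=O(\sqrt n)$. The main tool is an interpolation estimate in which some of the weights may be arbitrarily close together.

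\bigskip

\hrulefill

\tableofcontents

\section{Introduction}

\subsection{Introduction}

This article is about counting the exceptions in Roth's theorem and in Schmidt's Subspace Theorem. We first recall the question. Let $\alpha$ be a real algebraic irrational number, let $0<\delta\le1$, and let $N(\alpha,\delta)$ be the number of reduced fractions $p/q$, with $q\geq 1$, such that
\begin{equation}\label{roth}
|\alpha-p/q|<q^{-2-\delta}.
\end{equation}
Roth's theorem says that $N(\alpha,\delta)$ is finite. It gives no bound for the size of the solutions, but their number can be bounded, and in applications what matters is how the bound grows as $\delta\to0$. Davenport and Roth \cite{DR} obtained $\exp(O(\delta^{-2}))$, and Bombieri and van der Poorten \cite{BP} a power of $\delta^{-1}$. To our knowledge the best bound is that of Evertse (see \cite[Theorem 1.1]{Ev10}):
\[N(\alpha,\delta)\ll_\alpha\delta^{-3}\log(2/\delta).\]
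Davenport and Roth applied their count to the denominators $q_n$ of the convergents of $\alpha$, and found $\log\log q_n\ll n/\sqrt{\log n}$. Adamczewski and Bugeaud \cite[Theorem 4.1]{AB} improved this to $n^{2/3+\e}$. We shall replace the exponent $3$ by $2$, and the exponent $2/3$ by $1/2$.

\medskip

The natural setting is that of twisted heights. Let $K$ be a number field. For each place $v$, let $|\cdot|_v$ extend the usual or the $p$-adic absolute value of $\Q$, and put $d_v=[K_v:\Q_v]/[K:\Q]$. Let $\Sigma$ be a finite set of places containing the infinite ones, and let $n\ge2$. For $v\in\Sigma$, take independent linear forms $L_{v1},\dots,L_{vn}$ on $K^n$ and real numbers $c_{vj}$ with
\begin{equation}\label{norm}
c_{v1}+\dots+c_{vn}=0,\qquad |c_{vj}|\le1 .
\end{equation}
For $v\notin\Sigma$, let the $L_{vj}$ be the coordinates and put $c_{vj}=0$. For $Q\ge1$ set
\[\|x\|_{v,Q}=\max_j|L_{vj}(x)|_v\,Q^{-c_{vj}},\qquad H_Q(x)=\prod_v\|x\|_{v,Q}^{d_v}.\]
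This extends to $x\in\Qb^n$: at a place of a finite extension of $K$, one uses the forms and exponents of the place below it. The inequality to be studied is
\begin{equation}\label{tw}
H_Q(x)\le Q^{-\delta},\qquad x\in\Qb^n .
\end{equation}

The weight of a subspace $U\subset\Qb^n$ is $\wt(U)=\sum_vd_v\min_J\sum_{j\in J}c_{vj}$, where $J$ runs over the sets for which $(L_{vj}|_U)_{j\in J}$ is a basis of the dual of $U$. Let $T$ be the smallest proper subspace maximizing $\wt(U)/(n-\dim U)$. It is defined over $K$, and it belongs to a finite set which depends only on the forms \cite[\S2.4]{EF}. Following Faltings and W\"ustholz \cite{FW}, the system is called \emph{semistable} if $T=0$, that is, if $\wt(U)\le0$ for all $U$. Keeping only the dependence on $\delta$, the result of Evertse and Ferretti reads as follows.

\medskip

\noindent\textbf{Theorem} (\cite[Theorems 2.1 and 2.3]{EF}). \textit{There is a constant $C$, depending only on $K$, $\Sigma$ and the forms, with the following properties for $0<\delta\le1$. The $Q\ge C^{1/\delta}$ for which \eqref{tw} has a solution outside $T$ lie in at most $C\delta^{-2}\log(2/\delta)$ intervals $[A,A^{C/\delta})$. There are at most $C\delta^{-3}\log^2(2/\delta)$ proper subspaces such that, for each $Q\ge C^{1/\delta}$, one of them contains all the solutions of \eqref{tw}.}

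\rem The exponent $3$ arises as follows. Roth's method excludes a family of about $\delta^{-2}$ solutions whose logarithmic heights have large successive ratios. The gap principle, however, only handles intervals such as $[A,A^{1+\delta})$. At least $\delta^{-1}$ of these are needed to cover each of the long intervals.

\medskip

Our aim is to make use of all the solutions, including those whose heights are close together.

\subsection{Statement of the results}

\begin{theo}\label{t1}
There is a constant $C$, depending only on $K$, $\Sigma$ and the forms $L_{vj}$, such that the following hold for all exponents satisfying \eqref{norm}.
\begin{enumerate}
\item Let $\delta_1,\dots,\delta_m\in(0,1]$, let $x_1,\dots,x_m\in\Qb^n\setminus T$, and let $Q_1,\dots,Q_m$ be real numbers with
\[H_{Q_i}(x_i)\le Q_i^{-\delta_i},\qquad \log Q_{i+1}\ge(1+\delta_i)\log Q_i\quad(i<m),\qquad\log Q_1\ge Cm^6.\]
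Then $\delta_1^2+\dots+\delta_m^2\le C$.
\item For $0<\delta\le1$, the $Q\ge e$ for which \eqref{tw} has a solution outside $T$ lie in at most $C\delta^{-2}$ intervals $[A,A^{1+\delta})$.
\item For $0<\delta\le1$, there are at most $C\delta^{-2}$ proper subspaces of $\Qb^n$, defined over $K$, such that for each $Q\ge C^{1/\delta}$ one of them contains all the solutions of \eqref{tw}.
\end{enumerate}
\end{theo}

Let us compare this with the preceding theorem.
\begin{enumerate}
\item The separation required in point 1 is of the same order as in the gap principle. This is where the factor $\delta^{-1}$ is saved.
\item For the measure $d\log\log Q$, the exceptional set in point 2 has measure $O(\delta^{-1})$. The earlier bound was $O(\delta^{-2}\log^2(2/\delta))$.
\item Finite places are allowed, so the systems occurring in the theorems of Ridout and Schlickewei are included.
\end{enumerate}

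The improvement concerns $\delta$ alone. Our constant depends on the field and on the heights of the forms, whereas the counts of large solutions in \cite{Ev10,EF} do not depend on these heights. We obtain no bound for the size of the solutions.

\medskip

For a single algebraic number we deduce the following two statements.

\begin{theo}\label{t2}
For every real algebraic irrational $\alpha$ there is a constant $C(\alpha)$ such that
\[N(\alpha,\delta)\le C(\alpha)\,\delta^{-2}\qquad(0<\delta\le1).\]
\end{theo}

Let $\log^*n$ be the number of times the logarithm must be applied to $n$ to reach a number $\le1$.

\begin{theo}\label{t3}
Let $(p_k/q_k)$ be the convergents of a real algebraic irrational $\alpha$. For $n\ge3$,
\[\log\log q_n\ll_\alpha\sqrt n\qquad\text{and}\qquad\sum_{k=2}^n\Big(\frac{\log q_{k+1}}{\log q_k}-1\Big)^2\ll_\alpha\log^*n .\]
\end{theo}

\rem The factor $\log^*n$ comes from the condition $\log Q_1\ge Cm^6$. We do not prove that the series converges.

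\medskip

The proof uses an interpolation determinant in the sense of Laurent \cite{Lau}. Its shape is taken from OpenAI's proof that $\pi$ has irrationality exponent $2$ \cite{OA} (see also \cite{LJZ}): there is one variable for each approximation, and polynomials of bounded weighted degree are evaluated on weighted jets at many points. From that work we also take the use of an inequality on curves to obtain a nonzero minor. The weights there are widely separated, and our main task is to allow close ones. Positivity on a blow-up goes back, in this context, to the proofs of Dyson's lemma in \cite{EV,Na}, and the descent by the product theorem to \cite{Fa,FW}. Algebraicity enters the determinant through a fact familiar from sums of dilates \cite{KL}: if $A$ is a box in the ring of integers of a number field containing $\alpha$, then $|A+\alpha A|\ll|A|$.

Section \ref{s2} collects the tools. Section \ref{s3} proves the interpolation estimate, for which Proposition \ref{average} is the new ingredient. Sections \ref{s4} and \ref{s5} complete the proof of Theorem \ref{t1}. The last two sections deduce Theorems \ref{t2} and \ref{t3}.

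\section{Weights, the index and B\'ezout's theorem}\label{s2}

\subsection{Weights}

Give each coordinate $X_i$ of a complex affine space two positive rational weights $w_i\le t_i$. Let $\Pol(h)$ be the span of the monomials $X^a$ with $w\cdot a\le h$; we say that its elements have \emph{weighted degree} at most $h$. For a point $y$, let $J_y(h)$ be the ideal spanned by the $(X-y)^b$ with $t\cdot b\ge h$; we say that its elements have \emph{order} at least $h$ at $y$.

Let $Z$ be an irreducible subvariety of dimension $k$, with ideal $I$. We write $\deg Z$ for its ordinary degree. Let $q(h)$ be the dimension of the image of $\Pol(h)$ in $\C[X]/I$, and put $\ell_y(h)=\dim\C[X]/(I+J_y(h))$. The associated graded rings are quotients of weighted polynomial rings. The Hilbert--Serre theorem, and comparison with the ordinary Hilbert and Hilbert--Samuel functions, therefore give
\[q(h)=e(Z)h^k+o(h^k),\qquad\ell_y(h)=e_y(Z)h^k+o(h^k),\]
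with $e(Z)>0$. Since $w_i\le t_i$, the space $\Pol(h)$ maps onto $\C[X]/J_y(h)$. Hence $0\le e_y(Z)\le e(Z)$.

\subsection{The index}

Let $G$ be a polynomial in several groups of variables, and attach a number $r_i>0$ to the $i$-th group. The \emph{index} of $G$ at a point is the least value of $\sum|b_i|/r_i$ over the derivatives $\partial^bG$ which do not vanish there. Here $|b_i|$ is the order of differentiation in the $i$-th group. We use Faltings' product theorem in the following form (\cite[\S3]{Fa}; see the corollary to Theorem 1 of \cite{Ev95}).

\begin{prop}\label{product}
Let $\e>0$ and $\mathbb P=\mathbb P^{n_1}\times\dots\times\mathbb P^{n_p}$ over $\C$, with $p\ge2$. There is a number $\omega$, depending only on $\e$ and the $n_i$, with the following property. Let $G\ne0$ be a form of multidegree $(r_1,\dots,r_p)$, with $r_i/r_{i+1}\ge\omega$ for $i<p$. Then every irreducible subvariety along which $G$ has index at least $\e$ lies in a product $Z_1\times\dots\times Z_p\ne\mathbb P$ of irreducible varieties of degrees at most $\omega$.
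\end{prop}

\subsection{B\'ezout's theorem}

We also need a crude estimate with no hypothesis on the ratios of the degrees. Its proof is the usual argument of zero estimates \cite{Ph,Fa}.

\begin{lemm}\label{bezout}
Let $0<\e\le1$ and let $F\in\C[X_1,\dots,X_m]$ have degree at most $r_i$ in $X_i$. Let $\Lambda$ be a line on which $F$ is not identically zero. Then $F$ has index greater than $\e$ at no more than $(m^3/\e)^m$ points of $\Lambda$.
\end{lemm}

\demo For $0\le j\le m$, let $Z_j$ be the locus where the index exceeds $j\e/m$. It is defined by the $\partial^bF$ with $\sum b_i/r_i\le j\e/m$. These $m+1$ sets decrease and have dimension less than $m$. So each point of $Z_m$ lies, for some $j<m$, on a common irreducible component $W$ of $Z_j$ and $Z_{j+1}$.

Fix $j$ and a set $\mathcal B\subset\{1,\dots,m\}$ with $m-p$ elements, $p\ge1$. For a common component $W$ of codimension $p$, let $d_{\mathcal B}(W)$ be the number of its points in a general fibre of $\C^m\to\C^{\mathcal B}$. These points are isolated in the intersection of $Z_j$ with the fibre. They are thus isolated zeros, on the fibre, of $p$ general linear combinations of the equations of $Z_j$. These combinations have index greater than $\e/m$ at each such point. Counting monomials, we see that each local intersection multiplicity is at least $(\e/m)^p\prod_{i\notin\mathcal B}r_i/p!$. By B\'ezout's theorem on $(\mathbb P^1)^p$, the sum of these multiplicities is at most $p!\prod_{i\notin\mathcal B}r_i$. Hence
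\[\sum_Wd_{\mathcal B}(W)\le p!^2(m/\e)^p.\]

No $W$ contains $\Lambda$, so $W$ meets $\Lambda$ in at most $\deg W\le(m-p)!\sum_{\mathcal B}d_{\mathcal B}(W)$ points. Summing over $j$, $p$ and $\mathcal B$ gives at most $m\sum_{p=1}^m m!\,p!\,(m/\e)^p\le(m^3/\e)^m$ points.\fin

\section{Proof of point 1 of Theorem \ref{t1}: interpolation}\label{s3}

Here is the plan. The solutions $x_1,\dots,x_m$ provide $m$ variables, whose weights may be close. We add $M$ auxiliary vectors, of twisted height $Q^{o(1)}$ at much larger and widely separated values of $Q$. Evaluating a box of integral linear forms at all these vectors gives a finite subset of $\C^{m+M}$. We want the jets at its points to be almost independent. By the product theorem, the only obstructions to consider are the varieties $Z\times\C^M$. To exclude them we use the fact that, in the first $m$ coordinates, the points lie on lines with many points on each. The product formula, applied to a nonzero minor in Section \ref{s4}, then bounds $\sum\delta_i^2$.

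Throughout this section we assume that the first $m$ weights satisfy
\begin{equation}\label{weights}
w_i<t_i\le2w_i\quad(i\le m),\qquad t_i\le w_{i+1}\quad(i<m),
\end{equation}
and we put $\theta=\prod_{i\le m}w_i/t_i\ge2^{-m}$. A line in $\C^m$ is \emph{oblique} if no coordinate is constant on it.

\begin{lemm}\label{generic}
Let $Z\subset\C^m$ be irreducible and let $\Lambda$ be an oblique line. Then $e_y(Z)\le\theta\,e(Z)$ for all $y\in\Lambda$ outside a countable set.
\end{lemm}

\demo An affine change of each coordinate preserves weighted degrees and orders, so we may assume that $\Lambda$ is the diagonal. Put $Y_i=X_{i+1}-X_i$ for $i<m$. Then $Y_i$ has weighted degree $w_{i+1}$, and it has order $t_i$ at every point of $\Lambda$.

Order $\N^{m-1}$ by the value of $\sum t_ia_i$, breaking ties lexicographically. The initial exponent of a nonzero $f=\sum f_a(X_1)Y^a$ is the least $a$ with $f_a\ne0$. Since $X_1=X_m-\sum Y_i$, the expansion of $f$ in $\C[X_m][Y]$ has the same initial exponent, with coefficient $f_a(X_m)$. Let $\mathfrak S$ be the set of exponents which are not initial for any element of the ideal $I$ of $Z$. The $X_1^jY^a$ with $a\in\mathfrak S$ are independent modulo $I$. Thus
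\begin{equation}\label{low}
q(h)\ge\#\Big\{(j,a)\in\N\times\mathfrak S:\ w_1j+\sum w_{i+1}a_i\le h\Big\}.
\end{equation}

For each $a\notin\mathfrak S$ choose an element of $I$ with initial exponent $a$. Take $y=(\lambda,\dots,\lambda)$, where $\lambda$ is not a root of any of their initial coefficients. Modulo $I+J_y(h)$, these coefficients have inverses in $\C[X_m]$, and all but finitely many $Y^a$ vanish. By descending induction, the quotient is generated over $\C[X_m]$ by the $Y^a$ with $a\in\mathfrak S$. Using the powers of $X_m-\lambda$, we get
\begin{equation}\label{up}
\ell_y(h)\le\#\Big\{(j,a)\in\N\times\mathfrak S:\ t_mj+\sum t_ia_i<h\Big\}.
\end{equation}

As the complement of a monomial ideal, $\mathfrak S$ is a finite disjoint union of translates of sets $\N^{\mathcal B}$, with $\mathcal B\subset\{1,\dots,m-1\}$. For each of them, the ratio of its contributions to \eqref{up} and to \eqref{low} tends to
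\[\frac{w_1}{t_m}\prod_{i\in\mathcal B}\frac{w_{i+1}}{t_i}\ \le\ \frac{w_1}{t_m}\prod_{i<m}\frac{w_{i+1}}{t_i}=\theta .\]
This proves the lemma.\fin

We now pass from very general points to an average over given points. The number of points required will depend neither on $Z$ nor on the gaps between the weights.

\begin{prop}\label{average}
Let $\mathcal Y$ be a finite set of at least $2^{7m^2}$ points on an oblique line $\Lambda$. For every irreducible $Z\subset\C^m$,
\[\sum_{y\in\mathcal Y}e_y(Z)\le2\theta\,|\mathcal Y|\,e(Z).\]
\end{prop}

\demo Put $k=\dim Z$, and let $h_0$ bound the weighted degrees of a set of generators of $I$. For a large integer $h$, let $V$ be the image of $\Pol(h)$ in $\C[X]/I$. For $y\in\C^m$, let $V_y(\xi)\subset V$ be spanned by the $(X-y)^a$ with $w\cdot a\le h$ and $t\cdot a\ge\xi$. Modulo $J_y(\xi)$, the ideal $I$ is spanned by elements of weighted degree at most $\xi+h_0$. Therefore
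\begin{equation}\label{codim}
\dim V/V_y(\xi)=\ell_y(\xi)\qquad(0\le\xi\le h-h_0).
\end{equation}

Let $E$ be a set of $q(h)$ exponents $a$ with $w\cdot a\le h$. Put $t(E)=\sum_{a\in E}t\cdot a$, and let $F_E(y)$ be the determinant of the vectors $(X-y)^a$, $a\in E$, in a fixed basis of $V$. This is a polynomial in $y$, of degree at most $r_i=hq(h)/w_i$ in $y_i$. Choosing a basis adapted to the filtration $V_y(\cdot)$ shows that
\[\sigma(y):=\int_0^\infty\dim V_y(\xi)\,d\xi=\max\{t(E):\ F_E(y)\ne0\}.\]

Choose $y^*\in\Lambda$ satisfying Lemma \ref{generic}, and such that $F_E(y^*)\ne0$ for all $h$ and $E$ with $F_E|_\Lambda\ne0$. This excludes only countably many points. For $y\in\Lambda$ we then have $\dim V_y(\xi)\le\dim V_{y^*}(\xi)$ for every $\xi$. With \eqref{codim}, this gives
\begin{equation}\label{jump}
\sigma(y^*)-\sigma(y)\ge\big(e_y(Z)-e_{y^*}(Z)\big)\frac{h^{k+1}}{k+1}-o(h^{k+1}).
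\end{equation}

Take $E$ with $F_E(y^*)\ne0$ and $t(E)=\sigma(y^*)$. The derivative $\partial^bF_E$ is a linear combination of determinants $F_{E'}$ with $t(E')=t(E)-t\cdot b$. So it vanishes at $y$ whenever $t\cdot b<\sigma(y^*)-\sigma(y)$. As $t_i\le2w_i$, the index of $F_E$ at $y$ is at least
\[\frac{\sigma(y^*)-\sigma(y)}{2hq(h)}.\]

Suppose that $y\in\mathcal Y$ and $e_y(Z)\ge\frac32\theta e(Z)$. By \eqref{jump}, this index is at least $\theta/(4k+4)-o(1)$, which exceeds $\theta/(10m)$ for large $h$. By Lemma \ref{bezout}, the number of such $y$ is at most
\[(10m^4/\theta)^m\le2^{5m^2}\le\tfrac12\theta|\mathcal Y|.\]
Each of them contributes at most $e(Z)$ to the sum, and the result follows.\fin

\begin{prop}\label{interp}
Fix weights satisfying \eqref{weights} and an integer $M\ge2$, and put $N=m+M$. There is a number $\omega\geq 2$, depending only on these data, with the following property. Let further rational weights satisfy $w_j\ge\omega w_{j-1}$ and $w_j\le t_j\le2w_j$ for $m<j\le N$. Let $P_s=(y_s,z_s)\in\C^m\times\C^M$, $s\in S$, be a finite family. Assume that:
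\begin{enumerate}
\item[(a)] $S$ is partitioned into classes of size at least $2^{7m^2}$, and in each class the $y_s$ are distinct points of an oblique line;
\item[(b)] each of the last $M$ coordinates is injective on $S$;
\item[(c)] $|S|\prod_{i\le N}w_i/t_i\le1/4$.
\end{enumerate}
Then, as $h\to\infty$ through the multiples of a suitable integer, the map
\begin{equation}\label{eval}
\Pol(h)\longrightarrow\bigoplus_{s\in S}\C[X_1,\dots,X_N]/J_{P_s}(h)
\end{equation}
has rank asymptotic to the dimension of its target, that is, to $|S|h^N/(N!\prod t_i)$.
\end{prop}

\demo For an irreducible curve $\Gamma\subset\C^N$ put
\[\deg_w\Gamma=\sum_p\max\Big(0,\max_i\frac{-\ord_pX_i}{w_i}\Big),\qquad
\mult_s\Gamma=\sum_{p\mapsto P_s}\min_i\frac{\ord_p(X_i-P_{s,i})}{t_i},\]
where $p$ runs over the smooth projective model of $\Gamma$. We first prove that
\begin{equation}\label{curve}
\sum_s\mult_s\Gamma\le\deg_w\Gamma .
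\end{equation}

Suppose that $\Gamma$ violates \eqref{curve}. Counting zeros and poles shows that a polynomial of weighted degree at most $h$ vanishes on $\Gamma$ if, modulo the ideal of $\Gamma$, it has order at least $h$ at every $P_s$. The same count for a nonconstant coordinate gives $\mult_s\Gamma\le\deg_w\Gamma$ for each $s$. So $\Gamma$ contains at least two of the $P_s$. By (b), none of the last $M$ coordinates is constant on $\Gamma$.

\medskip

\noindent\textbf{Claim:} for every $D$ there are $\omega(D)$ and $D'$, depending only on $D$ and the fixed data, with the following property. If $\omega\ge\omega(D)$ and $\Gamma\subset Z\times\C^M$, with $Z$ irreducible and $\deg Z\le D$, then $\Gamma\subset Z'\times\C^M$ for some irreducible $Z'\subsetneq Z$ with $\deg Z'\le D'$.

\medskip

Starting from $Z=\C^m$, the claim gives a contradiction in at most $m+1$ steps, if $\omega$ is large enough. So it implies \eqref{curve}. We prove it in three steps. Put $k=\dim Z$, let $I$ be the ideal of $Z\times\C^M$, and write $X'=(X_{m+1},\dots,X_N)$.

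\medskip

\noindent\textit{An auxiliary polynomial.} Sum over the exponents of $X'$. The image of $\Pol(h)$ modulo $I$, and the quotient by $I+J_{P_s}(h)$, then have dimensions
\[\frac{k!\,e(Z)\,h^{k+M}}{(k+M)!\prod_{j>m}w_j}\qquad\text{and}\qquad\frac{k!\,e_{y_s}(Z)\,h^{k+M}}{(k+M)!\prod_{j>m}t_j},\]
up to $o(h^{k+M})$. By (a), (c) and Proposition \ref{average}, the sum over $s$ of the second quantity is at most half of the first. Moreover $(1+\frac1{2N})^N<2$. So for large $h$ there is $f\in\Pol(h)\setminus I$ with
\[f\in I+J_{P_s}\big((1+\tfrac1{2N})h\big)\qquad\text{for all }s.\]

\noindent\textit{Differentiation.} Let $u=(u_1,\dots,u_k):Z\to\C^k$ be a general linear projection. It is finite of degree $\deg Z$, and $|X_i|\ll1+|u|$ on $Z$. For $i\le m$, the minimal polynomial $F_i(u,\cdot)$ of $X_i$ over $\C(u)$ has total degree at most $D$. Let $F_i'$ be its derivative in the last variable, and put $\Theta=\prod_iF_i'(u,X_i)$. Then $\Theta$ has ordinary degree at most $mD$ and is not identically zero on $Z$. If $\Theta$ vanishes on $\Gamma$, a component of $Z\cap\{\Theta=0\}$ serves as $Z'$. Assume that it does not.

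Where $\Theta\ne0$, the implicit function theorem shows that $Z$ is smooth, with local coordinates $u$, and that $\partial X_i/\partial u_l=-\partial_{u_l}F_i/F_i'$. So $\Theta\,\partial/\partial u_l$ is induced by a vector field on $\C^m$ which preserves $I$ and has polynomial coefficients of degree at most $mD$. This field raises weighted degrees by at most $mDw_m$ and lowers orders by at most $t_m$. For $j>m$, the operator $\partial/\partial X_j$ does not raise weighted degrees, and it lowers orders by at most $2w_j$.

Define $\e$ by $\e(mDw_m+t_m+2)=1/(2N)$. Apply to $f$ at most $\e h$ of the vector fields, together with any $\partial_{X'}^b$ such that $\sum w_jb_j\le\e h$. Modulo $I$, the result still has order at each $P_s$ at least equal to its weighted degree. So it vanishes on $\Gamma$. By induction on $|a|$,
\begin{equation}\label{vanish}
\partial_u^a\partial_{X'}^bf=0\ \text{ on }\Gamma\cap\{\Theta\ne0\}\qquad\Big(|a|\le\e h,\ \sum w_jb_j\le\e h\Big).
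\end{equation}

\noindent\textit{The product theorem.} Let $G\in\C[u,X']$ be the norm of $f|_{Z\times\C^M}$. It is nonzero, and it is divisible by $f$ in the coordinate ring of $Z\times\C^M$. So it too satisfies \eqref{vanish}. Its degree is at most $Dh/w_1$ in $u$, and at most $Dh/w_j$ in $X_j$. Choose $h$ so that these numbers are integers. Then $G$ defines a form on $\mathbb P^k\times(\mathbb P^1)^M$, the first factor being omitted if $k=0$. Along the image of $\Gamma$ its index is at least $\e\min(1,w_1)/D$, a bound which does not involve the last $M$ weights.

If $\omega\ge\omega(D)$, Proposition \ref{product} places the image of $\Gamma$ in a proper product whose factors have degrees at most $\omega(D)$. None of the last $M$ factors is a point. Hence $k>0$, and $u(\Gamma)$ lies in a hypersurface of degree at most $\omega(D)$. A component of its preimage in $Z$ serves as $Z'$. This proves the claim, with $D'=\max(mD^2,D\omega(D))$, and with it \eqref{curve}.

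\medskip

It remains to deduce the rank. Choose a positive integer $h_0$ such that all $h_0/w_i$ and $h_0/t_i$ are integers. Let $\mathbb X\supset\C^N$ be the projective toric variety of the simplex $\{a\ge0,\ w\cdot a\le h_0\}$, so that $H^0(\mathbb X,\mathcal O(r))=\Pol(rh_0)$. Let $\mathcal J$ be the ideal sheaf generated near each $P_s$ by the $(X_i-P_{s,i})^{h_0/t_i}$, and trivial elsewhere. Let $\pi$ be its blow-up and $\mathcal E$ the exceptional divisor, and put $\mathcal L=\pi^*\mathcal O(1)-\mathcal E$.

The degree of $\mathcal L$ on the strict transform of a curve $\Gamma\subset\C^N$ is $h_0(\deg_w\Gamma-\sum_s\mult_s\Gamma)\ge0$. Its degree is positive on contracted curves and on curves at infinity. So $\mathcal L$ is nef, and
\[\mathcal L^N=h_0^N\Big(\frac1{\prod w_i}-\frac{|S|}{\prod t_i}\Big).\]
For $r\ge N$ we have $J_{P_s}(rh_0)\subset\mathcal J^{r-N}$ near $P_s$. So for $h=rh_0$ the kernel of \eqref{eval} embeds in $H^0(r\mathcal L+N\mathcal E)$. By asymptotic Riemann--Roch for nef divisors \cite[Corollary 1.4.41]{Laz}, this space has dimension $\mathcal L^Nr^N/N!+O(r^{N-1})$. Subtracting from $\dim\Pol(h)\sim h^N/(N!\prod w_i)$ gives the proposition.\fin

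\section{End of the proof of point 1 of Theorem \ref{t1}}\label{s4}

In this section and the next, the constants $C_1,C_2,\dots$ and those implied by $\ll$ depend only on $K$, $\Sigma$ and the forms. We first treat the semistable case. The following lemma supplies the auxiliary vectors.

\begin{lemm}\label{aux}
Assume that the system is semistable. Let $\e>0$, and let $\Phi$ be a finite set of nonzero linear forms on $K^n$. For every large $Q$ there is $x\in K^n$ with $H_Q(x)\le Q^\e$ and $\varphi(x)\ne0$ for all $\varphi\in\Phi$.
\end{lemm}

\demo By \eqref{norm}, the adelic convex body $\{\|x\|_{v,Q}\le1\text{ for all }v\}$ has volume $\gg1$. By Minkowski's second theorem in adelic form \cite[Theorem 3]{BV}, its successive minima satisfy $\lambda_1\cdots\lambda_n\ll1$. Since $T=0$, the theorem of Evertse and Ferretti gives $\lambda_1\ge Q^{-o(1)}$. Hence $\lambda_n\le Q^{o(1)}$. Take independent vectors realizing the minima. Some combination of them with coefficients in $\{0,\dots,|\Phi|\}$ is not a zero of $\prod_{\varphi\in\Phi}\varphi$, and it has the required height.\fin

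\noindent\textbf{Choice of the data.} Replace each $\delta_i$ by a rational number in $(\delta_i/2,\delta_i)$, and then increase the $Q_i$ slightly. We may thus assume that $\delta_i$ and $\log Q_i$ are rational. Let $\kappa\in(0,1]$ be a rational constant, to be chosen at the end, and put
\[w_i=\log Q_i,\qquad t_i=(1+\kappa\delta_i)w_i\quad(i\le m),\qquad\tau=\Big(\sum_{i\le m}\delta_i^2\Big)^{1/2}.\]
These weights satisfy \eqref{weights}. We must bound $\tau$.

Put $d=[K:\Q]$ and fix a $\Z$-basis of $\mathcal O_K^n$. Let $\mathrm{Box}(B)$ be the set of elements whose $nd$ coordinates lie in $\{0,\dots,B-1\}$, and write $\langle\gamma,x\rangle$ for the standard bilinear pairing. The polynomial $\prod_{i\le m}\langle\gamma,x_i\rangle$ in the coordinates of $\gamma$ is nonzero and has degree $m$. So it does not vanish at some $\gamma_0\in\mathrm{Box}(m+1)$. Set
\[B=m2^{7m^2},\qquad S=\mathrm{Box}(B)+\{j\gamma_0:\ 0\le j<2^{7m^2}\}.\]
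Then $\mathrm{Box}(B)\subset S\subset\mathrm{Box}(2B)$, and each class of $S$ modulo $\Z\gamma_0$ has at least $2^{7m^2}$ elements.

Put $M=\lceil\log^2(8|S|)\rceil$ and $N=m+M$, so that $N\ll m^4$. Choose a rational $\rho>0$ with $4\theta|S|\le\rho^M\le8\theta|S|$. Then $1<\rho\le2$ and $M\log^2\rho\le1$.

Let $\omega$ be given by Proposition \ref{interp}. For $j=m+1,\dots,N$ in turn, Lemma \ref{aux} provides a rational $w_j=\log Q_j\ge\omega w_{j-1}$ and a vector $x_j\in K^n$ such that $\gamma\mapsto\langle\gamma,x_j\rangle$ is injective on $S$ and
\begin{equation}\label{neutral}
\log H_{Q_j}(x_j)\le w_j/(N+1).
\end{equation}
Put $t_j=\rho w_j$ for $j>m$, and $\eta_i=\log(t_i/w_i)$ for all $i\le N$. We have
\begin{equation}\label{eta}
\frac18\le|S|\prod_{i\le N}\frac{w_i}{t_i}\le\frac14,\qquad\sum_{i\le N}\eta_i^2\le1+\kappa^2\tau^2.
\end{equation}
The points $P_\gamma=(\langle\gamma,x_i\rangle)_{i\le N}$, $\gamma\in S$, satisfy all the hypotheses of Proposition \ref{interp}. From now on these data are fixed, and only $h$ tends to infinity. Put $g=h/(N+1)$.

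\medskip

\noindent\textbf{The determinant.} Let $\mathcal A=\{a\in\N^N:w\cdot a\le h\}$. The matrix of \eqref{eval} has columns indexed by $a\in\mathcal A$, rows indexed by the $(\gamma,b)$ with $t\cdot b<h$, and entries $\binom abP_\gamma^{a-b}$. Let $\Delta\ne0$ be a minor of maximal size $R$. By Proposition \ref{interp} and \eqref{eta}, it uses a proportion $1-o(1)$ of the rows, and
\begin{equation}\label{density}
R\ge(1/8-o(1))\,|\mathcal A| .
\end{equation}

Let $\nu_i$ be the mean of $a_i$ over the columns of $\Delta$, minus the mean of $b_i$ over its rows. A nonzero entry has $b_i\le a_i$ for all $i$. So $\nu_i\ge0$, and $\sum\nu_iw_i\le h$.

Let $K'\supset K$ be a number field containing the coordinates of the $x_i$. For a place $u$ of $K'$ put $\lambda_{ui}=\|x_i\|_{u,Q_i}$. If $u$ does not lie above $\Sigma$, then $|\langle\gamma,x_i\rangle|_u\le\lambda_{ui}$, and so
\begin{equation}\label{good}
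\frac1R\log|\Delta|_u\le\sum_i\nu_i\log\lambda_{ui}.
\end{equation}

\begin{lemm}\label{local}
If $u$ lies above $\Sigma$, and the constant in the hypothesis $\log Q_1\ge Cm^6$ is large enough, then
\[\frac1R\log|\Delta|_u\le\sum_i\nu_i\log\lambda_{ui}+C_1g\,(1+\kappa^2\tau^2)+o(h).\]
\end{lemm}

\demo Drop the place from the notation, and number the forms so that $c_1\ge\dots\ge c_n$. Write $\langle\gamma,x\rangle=\sum_r\varphi_r(\gamma)L_r(x)$, where the $\varphi_r$ are independent $K$-linear forms. Let $S_r$ be the image of $S$ under $(\varphi_1,\dots,\varphi_r)$. Thus $S_0$ is a point, and $S_n$ is in bijection with $S$. For $\gamma\in S$, the number $\varphi_r(\gamma)$ lies in a fixed fractional ideal and has coordinates $\ll B$. With $\ell=d\log B$, it follows that
\begin{equation}\label{small}
\log(8|S_r|)\le r\ell+C_2,\qquad|\varphi_r(\gamma)|_u\ll B.
\end{equation}

We move from the origin to $P_\gamma$ in $n$ steps, the $r$-th step being $\big(\varphi_r(\gamma)L_r(x_i)\big)_{i\le N}$. The point reached after $r$ steps depends only on the image of $\gamma$ in $S_r$. Re-expanding a polynomial at each step shows that our matrix consists of some of the rows of a product $\mathcal T_n\cdots\mathcal T_1$. Here $\mathcal T_r$ has rows indexed by $S_r\times\mathcal A$ and columns indexed by $S_{r-1}\times\mathcal A$. Its entry in row $(\psi_1,\dots,\psi_r;b)$ and column $(\psi_1,\dots,\psi_{r-1};a)$ is
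\[\binom ab\prod_i\big(\psi_rL_r(x_i)\big)^{a_i-b_i},\]
and its other entries are zero. Since $\sum a_i\le h/w_1$, this entry has absolute value at most
\[(C_3B)^{h/w_1}\,e^{c_r(w\cdot a-w\cdot b)}\prod_i\lambda_{ui}^{a_i-b_i}.\]

Expand $\Delta$ by the Cauchy--Binet formula, and then expand each minor. There are at most $(|S||\mathcal A|)^{2nR}=e^{o(hR)}$ terms. Each term involves sets $E_r\subset S_r\times\mathcal A$ with $R$ elements, where $E_0$ and $E_n$ index the columns and the rows of $\Delta$. Let $A_r$ be the mean of $w\cdot a$ over $E_r$. The powers of the $\lambda_{ui}$ telescope. So the logarithm of the absolute value of the term, divided by $R$, is at most
\begin{equation}\label{term}
\sum_i\nu_i\log\lambda_{ui}+\sum_{r=1}^nc_r(A_{r-1}-A_r)+\frac{nh\log(C_3B)}{w_1}.
\end{equation}
Since $n(N+1)\log(C_3B)\ll m^6$ and $w_1\ge Cm^6$, the last summand is at most $g$.

We now estimate the $A_r$. Clearly $A_0\le h$. By \eqref{density}, the proportion of elements of $E_r$ with $w\cdot a\le\xi$ is at most $8|S_r|(\xi/h)^N+o(1)$, uniformly for $0\le\xi\le h$. Integrating up to $\xi=h(8|S_r|)^{-1/N}$ and using \eqref{small}, we get
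\[A_r\ge Ng\,(8|S_r|)^{-1/N}-o(h)\ge h-g\,(r\ell+C_2+1)-o(h).\]
The set $E_n$ contains almost all the rows, so the mean of $t_ib_i$ on it is $g+o(h)$. Also $\sum\eta_i\ge\log|S|\ge n\ell$ by \eqref{eta}. As $e^{-\eta}\le1-\eta+\eta^2/2$ for $\eta\geq0$, we obtain
\[A_n=g\sum_ie^{-\eta_i}+o(h)\le h-gn\ell+\frac g2\sum_i\eta_i^2+o(h).\]

Write $A_r=h-gr\ell+\e_r$. Since $\sum c_r=0$, the terms in $\ell$ cancel, and
\[\sum_{r=1}^nc_r(A_{r-1}-A_r)=c_1\e_0-\sum_{r=1}^{n-1}(c_r-c_{r+1})\e_r-c_n\e_n .\]
We have $1\ge c_1\ge0\ge c_n\ge-1$. So this is at most $2(C_2+1)g+\frac g2\sum\eta_i^2+o(h)$. The lemma follows from \eqref{term} and \eqref{eta}.\fin

\noindent\textbf{The product formula.} Multiply \eqref{good} and Lemma \ref{local} by $d_u$, and sum over the places of $K'$. By \eqref{neutral}, the auxiliary vectors contribute at most $\sum\nu_jw_j/(N+1)\le g$. Therefore
\begin{equation}\label{upper}
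\sum_{i\le m}\delta_iw_i\nu_i\le C_4\,g\,(1+\kappa^2\tau^2)+o(h),
\end{equation}
where $C_4$ is a positive integer independent of $\kappa$.

We bound the left side from below. For $a$ uniform in $\mathcal A$, the vector $(w_ia_i/h)$ is asymptotically uniform in the standard simplex of dimension $N$. The coordinates on this simplex have mean $1/(N+1)$, variance less than $1/(N+1)^2$, and negative covariances. So $\sum_{i\le m}\delta_iw_ia_i$ has mean $g\sum\delta_i+o(h)$, and standard deviation at most $g\tau+o(h)$. By \eqref{density} and the Cauchy--Schwarz inequality, its mean over the columns of $\Delta$ is at least $g\sum\delta_i-3g\tau-o(h)$.

The mean of $\sum_{i\le m}\delta_iw_ib_i$ over the rows is $g\sum\delta_i/(1+\kappa\delta_i)+o(h)$. Subtracting, we find
\[\sum_{i\le m}\delta_iw_i\nu_i\ge g\big(\tfrac12\kappa\tau^2-3\tau\big)-o(h).\]
Compare this with \eqref{upper}, divide by $g$, and let $h\to\infty$. With $\kappa=1/(4C_4)$ we obtain
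\[\tfrac14\kappa\tau^2\le3\tau+C_4 .\]
Thus $\tau\ll1$. This proves point 1 in the semistable case.

\medskip

\noindent\textbf{The general case.} As in \cite{FW,EF}, we pass to the quotient by $T$. Put $n'=n-\dim T$, and use integral linear forms vanishing on $T$ as coordinates on the quotient.

For $v\in\Sigma$, filter the dual space by the spans of the $L_{vj}$ with $c_{vj}\le c$. Choose a basis $(L'_{vj})$ of $T^\perp$ adapted to the induced filtration, and let $c'_{vj}$ be the corresponding jumps. Each $L'_{vj}$ is a combination of forms $L_{vi}$ with $c_{vi}\le c'_{vj}$. The bases can be chosen to depend only on $T$ and on the orderings of the exponents, so only finitely many systems of forms occur.

For any subspace $U$, the jumps on $U^\perp$, multiplied by $d_v$ and summed over all places, add up to $-\wt(U)$. Put $\bar c_v=\frac1{n'}\sum_jc'_{vj}$. Then $\sum d_v\bar c_v=-\wt(T)/n'\le0$. Give the quotient the exponents $(c'_{vj}-\bar c_v)/2$, which satisfy \eqref{norm}. Its twisted height $H'$ satisfies
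\[H'_{Q^2}(x\bmod T)\le C_5H_Q(x)\qquad(Q\ge1).\]
For $U\supset T$, the weight of $U/T$ in the new system is $\frac12\big(\wt(U)-(n-\dim U)\wt(T)/n'\big)$. This is $\le0$ by the definition of $T$, so the new system is semistable.

Discard the indices with $\delta_i\le1/m$; they contribute at most $1$ to $\sum\delta_i^2$. For the others, $\delta_i\log Q_i\ge C$. If $C$ is large, it follows that
\[H'_{Q_i^2}(x_i\bmod T)\le(Q_i^2)^{-\delta_i/4}\le e^{-C/2}.\]
If $n'=1$, then $H'$ is a positive constant on nonzero vectors, so no index remains when $C$ is large. If $n'\ge2$, the semistable case bounds $\sum(\delta_i/4)^2$. This completes the proof of point 1.\fin

\section{Proof of points 2 and 3 of Theorem \ref{t1}}\label{s5}

Let $C_0$ be the constant of point 1, and put $m=\lfloor C_0\delta^{-2}\rfloor+1$. Divide $[e,\infty)$ into the intervals
\[I_k=\{Q:\ (1+\delta)^k\le\log Q<(1+\delta)^{k+1}\},\qquad k\ge0 .\]
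The number of $k$ with $(1+\delta)^k<C_0m^6$ is $\ll\delta^{-1}\log(2/\delta)$. Suppose that $2m$ of the remaining intervals contain a $Q$ for which \eqref{tw} has a solution outside $T$. Choose $m$ of them whose indices have the same parity. Point 1 then gives $m\delta^2\le C_0$, which is false. This proves point 2.

Point 3 now follows from the usual gap principle (cf.\ \cite[Proposition 4.2]{EF}). Each interval in point 2 is covered by $2|\Sigma|$ intervals of the form $[A,A^{1+\delta/(2|\Sigma|)}]$, and we need only consider $A\ge C^{1/\delta}$. If $Q$ lies in such an interval and $x$ satisfies \eqref{tw}, then
\[H_A(x)\le(Q/A)^{|\Sigma|}H_Q(x)\le A^{-\delta/2}.\]
On the other hand, $n$ independent vectors satisfy $\prod_jH_A(x_j)\gg1$, by \eqref{norm} and the product formula for their determinant. So, for $C$ large, the vectors with $H_A(x)\le A^{-\delta/2}$ span a proper subspace. It is defined over $K$, because $H_A$ is invariant under $\mathrm{Gal}(\Qb/K)$. These subspaces, together with $T$, have the required property.\fin

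\section{Proof of Theorem \ref{t2}}\label{s6}

Let $K\subset\C$ be the normal closure of $\Q(\alpha)$, and let $\Sigma$ be its set of infinite places. For $v\in\Sigma$, choose an automorphism $\sigma_v$ of $K$ with $|\cdot|_v=|\sigma_v(\cdot)|$, and put
\[L_{v1}=X_1,\qquad L_{v2}=\sigma_v^{-1}(\alpha)X_1-X_2,\qquad(c_{v1},c_{v2})=(1,-1).\]
For a reduced fraction $p/q$ we then have
\begin{equation}\label{height}
H_Q(q,p)=\max\big(q/Q,\ Q\,|q\alpha-p|\big).
\end{equation}
If $p/q$ satisfies \eqref{roth} and $Q=q^{1+\delta/2}$, this is at most $q^{-\delta/2}\le Q^{-\delta/3}$. A proper subspace of $\Qb^2$ contains the vector $(q,p)$ of at most one reduced fraction. By point 3 of Theorem \ref{t1}, there are at most $9C\delta^{-2}$ solutions with $q\ge C^{3/\delta}$.

The solutions with $X\le q<2X$ lie in an interval of length $2X^{-2}$ and are at least $(2X)^{-2}$ apart. So there are at most $9$ of them. Hence only $O_\alpha(\delta^{-1})$ solutions have $q<C^{3/\delta}$.\fin

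\rem Lemma \ref{aux} was needed only for some arbitrarily large $Q$ with rational logarithm. For the present system, the convergents of $\alpha$, with $Q$ close to $q$, provide such vectors. The proof of Theorem \ref{t2} therefore does not presuppose Roth's theorem.

\section{The case of the convergents}\label{s7}

We prove Theorem \ref{t3}; implied constants now depend on $\alpha$. For $k\ge2$ define $\delta_k>0$ by $q_{k+1}=q_k^{1+\delta_k}$. Then
\[|\alpha-p_k/q_k|<\frac1{q_kq_{k+1}}=q_k^{-2-\delta_k}.\]
By Theorem \ref{t2}, the $\delta_k$ tend to $0$, and the $j$-th largest of them is $\ll j^{-1/2}$. Consequently
\[\log\log q_n\le\log\log q_2+\sum_{2\le k<n}\delta_k\ll\sqrt n .\]

For the second assertion, put
\[s_k=\log\log q_k,\qquad\e_k=\frac{\delta_k}{2+\delta_k},\qquad Q_k=\sqrt{q_kq_{k+1}} .\]
We have $\delta_k\ll\e_k\le s_{k+1}-s_k$. By \eqref{height},
\[H_{Q_k}(q_k,p_k)\le Q_k^{-\e_k},\qquad\log Q_{k+1}\ge\log q_{k+1}=(1+\e_k)\log Q_k .\]
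Discarding finitely many indices, we may assume that $(q_k,p_k)\notin T$ and $1\le s_k<s_{k+1}\le s_k+1$.

The indices with $\e_k\le s_{k+1}^{-2}$ contribute at most $\sum(s_{k+1}-s_k)s_{k+1}^{-2}\le1$ to $\sum\e_k^2$. Let $X$ be large and put $Y=e^{X/20}$. The number $m$ of other indices with $X\le s_k<Y$ is $\ll Y^3$, since each of them has $s_{k+1}-s_k\ge(Y+1)^{-2}$. Thus $Cm^6\le e^X\le\log Q_k$ for all of them. By point 1 of Theorem \ref{t1}, they contribute at most $C$ to $\sum\e_k^2$.

Starting from a fixed large $X$, the iterates of $X\mapsto e^{X/20}$ exceed $s_n\ll\sqrt n$ after $O(\log^*n)$ steps. Hence $\sum_{k=2}^n\delta_k^2\ll\log^*n$.\fin

\end{document}
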